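\documentclass[12pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}

\def\BN{\mathbb N}
\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\BR{\mathbb R}
\def\BC{\mathbb C}
\def\calC{\mathcal C}
\def\calF{\mathcal F}
\def\calK{\mathcal K}
\def\calM{\mathcal M}
\def\calO{\mathcal O}
\def\calR{\mathcal R}
\def\SL{\mathrm{SL}}
\def\PSL{\mathrm{PSL}}
\def\RT{\mathrm{RT}}
\def\tr{\operatorname{tr}}
\def\den{\operatorname{den}}
\def\Log{\operatorname{Log}}
\def\eps{\varepsilon}
\def\e{\mathsf e}
\def\im{\mathsf i}
\def\bb{\mathsf b}
\def\bn{\mathbf n}
\def\ba{\mathbf a}

\begin{document}
\title[Growth of quantum invariants at real quadratic points]{Growth of
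quantum invariants at real quadratic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The volume conjecture predicts the growth of the Kashaev invariant of a knot
along an orbit of a parabolic element of $\SL_2(\BZ)$. We study the same
problem for hyperbolic elements, whose orbits converge to real quadratic
points. We prove that for every knot the Kashaev invariant has a complete
asymptotic expansion along every such orbit, and that all growth rates in the
expansion are algebraic numbers, determined by Stark--Shintani invariants.
The same holds for the Witten--Reshetikhin--Turaev invariant of every closed
3-manifold. For the $4_1$ knot we find the leading rate in closed form. At
the golden ratio this identifies a constant observed numerically by Zagier.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Quantum invariants along orbits of the modular group}

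We write $\e(x)=e^{2\pi\im x}$ and $\BN=\{0,1,2,\dots\}$. A rational number
$x=M/N$ is always in lowest terms, with $N=\den(x)>0$. For a knot $K$, let
$J_{K,n}(q)$ be the $n$-th colored Jones polynomial, normalized to be $1$ on
the unknot, and set
$$
J_K(x)=J_{K,N}(\e(x)).
$$
Then $J_K(1/N)$ is the Kashaev invariant \cite{K95,MM}.

The sequence $1/N$ is an orbit of the parabolic map $x\mapsto x/(x+1)$. The
volume conjecture \cite{K97} says that for a hyperbolic knot of volume $V$,
the growth rate of $J_K$ along this orbit is $e^{V/2\pi}$. Zagier's Quantum
Modularity Conjecture \cite{Za} extends this prediction to the other
parabolic orbits with a rational limit. The predicted rates also appear when
a state-integral is evaluated at a rational point. Garoufalidis and Kashaev
\cite{GK} computed
\begin{equation}
\label{eq.IAB}
\int_{\BR+\im0}\Phi_\bb(t)^Be^{-A\pi\im t^2}dt,\qquad B>A>0,
\end{equation}
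for all rational $\bb^2>0$, where $\Phi_\bb$ is Faddeev's quantum dilogarithm
\cite{Fa}. For the $4_1$ knot and $\bb=1$ their answer is a linear
combination of $e^{\pm V/2\pi}$. In the work of Garoufalidis and Zagier
\cite{GZ}, such integrals are entries of a matrix that compares the
invariants at $x$ and at $\gamma x$, for $\gamma\in\SL_2(\BZ)$.

The remaining elements of infinite order in $\SL_2(\BZ)$ are hyperbolic. Their
orbits converge to real quadratic irrationals. The earlier results that we
know for these orbits concern the $4_1$ knot, whose invariant is a sum of
positive terms. Zagier \cite{Za} and Bettin--Drappeau \cite{BD} found
numerically that $\log J_{4_1}$ is about $1.1\,k$ at the $k$-th convergent of
the golden ratio. Aistleitner and Borda \cite{AB} proved that $J_{4_1}$ has an
exponential growth rate at every quadratic irrational, and raised the problem
of computing it in even one case.

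Our main theorem treats all knots and all closed 3-manifolds. For a closed
oriented 3-manifold $Y$ and for $x$ with odd numerator, let $\RT_Y(x)$ be the
$\mathrm{SU}(2)$ Witten--Reshetikhin--Turaev invariant at the primitive
$4N$-th root of unity $\e(x/4)$, normalized as in Section~\ref{sub.sums}.

\begin{theorem}
\label{thm.1}
Let $K$ be a knot, and let $\gamma\in\SL_2(\BZ)$ satisfy
$|\tr\gamma|=\eps+\eps^{-1}$ with $\eps>1$. There is a finite set $\Lambda$ of
nonzero algebraic numbers with the following property. For every $x\in\BQ$
there are polynomials $p_\mu\in\BC[k]$, indexed by the numbers
$\mu=\lambda\eps^{-m}$ with $\lambda\in\Lambda$ and $m\in\BN$, such that for
every $\rho>0$
\begin{equation}
\label{eq.main}
J_K(\gamma^kx)=\sum_{|\mu|\ge\rho}p_\mu(k)\,\mu^k+O(\rho^k),\qquad k\to\infty.
\end{equation}
The same holds for $\RT_Y$, for every closed oriented 3-manifold $Y$ and every
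orbit with odd numerators.
\end{theorem}

\begin{corollary}
\label{cor.rate}
Let $x_k$ be the convergents of a real quadratic irrational. For every knot
$K$, the number $\limsup_{k\to\infty}|J_K(x_k)|^{1/k}$ is algebraic.
\end{corollary}

Indeed, if $\ell$ is an even period of the continued fraction, then
$x_{k+\ell}=\gamma x_k$ for a fixed hyperbolic $\gamma$ and all large $k$. On
each residue class of $k$ modulo $\ell$, the upper limit is
$|\mu|^{1/\ell}$ for a largest $\mu$ with $p_\mu\ne0$, and it is $0$ if there
is no such $\mu$.

\subsection{The quantum dilogarithm at real quadratic points}
\label{sub.RM}

We now describe the numbers from which $\Lambda$ is built. A \emph{datum}
$(A,B)$ consists of a symmetric integer $d\times d$ matrix $A$, with diagonal
$\delta\in\BZ^d$, and a vector $B\in\BN^d$. For $\tau=\bb^2$ put
$t_0=\frac\im2(\bb^{-1}-\bb)$ and
\begin{equation}
\label{eq.F}
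\psi_\tau(y)=\frac{\Phi_\bb(t_0-\im y/\bb)}{\Phi_\bb(t_0)},\qquad
F_\tau(y)=\e\!\left(\frac{y^TAy+(\tau-1)\,\delta\cdot y}{2\tau}\right)
\prod_{j=1}^d\psi_\tau(y_j)^{B_j}.
\end{equation}
When $d=1$, the function $F_\tau$ is the integrand of \eqref{eq.IAB} in the
variable $t=t_0-\im y/\bb$, divided by its value at $y=0$.

A \emph{period} is a sequence $\bn=(n_1,\dots,n_r)$ of integers $n_i\ge2$, not
all equal to $2$. We read the index $i$ modulo $r$. A period determines
quadratic irrationals $\tau_i\in(0,1)$ and a unit $\eps>1$ by
\begin{equation}
\label{eq.tau}
\tau_i^{-1}=n_i-\tau_{i+1},\qquad \eps^{-1}=\tau_1\cdots\tau_r .
\end{equation}
Let $\gamma_\bn$ be the M\"obius map $x_{r+1}\mapsto x_1$ defined by
$x_i=1/(n_i-x_{i+1})$. It fixes $\tau_1$, with derivative $\eps^{-2}$.

Let $\gamma$ be hyperbolic. Start from the fractional part of its attracting
fixed point and iterate $x\mapsto\lceil1/x\rceil-1/x$. By reduction theory
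\cite[\S13]{Za81}, the resulting sequence is eventually periodic, and
\begin{equation}
\label{eq.conj}
\gamma=\eta\,\gamma_\bn\,\eta^{-1}\quad\text{in }\PSL_2(\BZ).
\end{equation}
Here $\bn$ is a repetition of the minimal period, and $\eta$ undoes the steps
that precede the period. We call $\bn$ a period of $\gamma$.

Let $C$ be the symmetric $r\times r$ matrix with
$(Cm)_i=n_im_i-m_{i-1}-m_{i+1}$, and let
$$
G=\BZ^r/C\BZ^r .
$$
Eliminating all but two generators presents $G$ as the cokernel of
$\gamma'-1$ on $\BZ^2$, where $\gamma'$ has eigenvalues $\eps^{\pm1}$. Hence
$|G|=\eps+\eps^{-1}-2$. For $a\in\BZ^r$, let $y_i(a)$ be the unique periodic
solution of
\begin{equation}
\label{eq.cycle}
y_i=\tau_i\,(y_{i+1}+a_i).
\end{equation}
The \emph{weight} of $\ba=(a^1,\dots,a^d)\in(\BN^r)^d$ is
$$
w(\ba)=\prod_{i=1}^rF_{\tau_i}\big(y_i(a^1),\dots,y_i(a^d)\big).
$$
Lemma~\ref{lem.weights} shows that when all $a^j$ are nonzero, $w(\ba)$ depends
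only on the class of $\ba$ in $G^d$. Using such representatives, we define the
finite sum
$$
Z_{A,B}(\bn)=\sum_{\ba\in G^d}w(\ba).
$$
For $d=0$ this sum is $1$.

Up to elementary factors, the products $\prod_i\psi_{\tau_i}(y_i(a))$ are the
ray class invariants of Stark and Shintani \cite{Sh}. Kopp \cite{Ko}
interpreted them as values of a modular cocycle, and Radchenko and Wheeler
\cite{RW} proved that they are algebraic. We state their theorem in
Appendix~\ref{sec.QDL}.

\subsection{Evaluation of the growth rates}

Write $\bn^k$ for the period $\bn$ repeated $k$ times.

\begin{theorem}
\label{thm.2}
Let $(A,B)$ be a datum with $B\in\{0,1\}^d$, and let $\bn$ be a period. There
are finitely many nonzero algebraic numbers $\lambda$, and nonzero integers
$\chi(\lambda)$, such that for all $k\ge1$
$$
Z_{A,B}(\bn^k)=(1-\eps^{-k})^d\sum_\lambda\chi(\lambda)\,\lambda^k .
$$
\end{theorem}

The set $\Lambda$ of Theorem~\ref{thm.1} consists of these numbers, multiplied
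by powers of $\eps$, for finitely many data that are read off from a diagram
of $K$ or a surgery diagram of $Y$.

The $4_1$ knot corresponds to $(A,B)=(1,2)$. Here we can also say which term
of \eqref{eq.main} dominates.

\begin{theorem}
\label{thm.3}
Let $\bn$ be a period of $\gamma$, and let $\lambda$ be the larger root of
\begin{equation}
\label{eq.quad}
\lambda^2-\frac{Z_{1,2}(\bn)}{1-\eps^{-1}}\,\lambda+\eps^3=0 .
\end{equation}
For every $x\in\BQ$, the sequence $\lambda^{-k}J_{4_1}(\gamma^kx)$ has a
positive limit.
\end{theorem}

\begin{corollary}
\label{cor.golden}
Let $x_k$ be the convergents of $\varphi=(1+\sqrt5)/2$, and let
$\theta=2.15372\ldots$ be the largest root of
$\theta^4-3\theta^3+3\theta^2-3\theta+1$. Then
$$
\lim_{k\to\infty}\frac1k\log J_{4_1}(x_k)=\frac12\log(\varphi^3\theta)
=1.1054\ldots
$$
\end{corollary}

To see this, note that $J_{4_1}(2-x)=J_{4_1}(x)$, and that the numbers $2-x_k$
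form two orbits of $x\mapsto1/(3-x)$. For $\bn=(3)$ we have $\eps=\varphi^2$
and $G=0$, so $Z_{1,2}(\bn)=\eps^2$ by Lemma~\ref{lem.weights}.
Equation~\eqref{eq.quad} becomes $\lambda^2-\varphi^5\lambda+\varphi^6=0$.
Thus $\lambda=\varphi^3\theta=9.1233\ldots$ with
$\theta+\theta^{-1}=\varphi^2$. For comparison,
$J_{4_1}(13/21)/J_{4_1}(5/8)\approx9.16$.

\begin{remark}
Theorem~\ref{thm.1} needs no hypothesis on the geometry of $K$, on a
triangulation, or on the solutions of the gluing equations. On the other hand,
it does not say which $p_\mu$ are nonzero, and for a general knot we have not
excluded that all of them vanish. The proof also applies to
$\sum_{n=1}^{N-1}|J_{K,n}(\e(x))|^2$. This sum is at least $1$, so its
expansion is never zero. Our method requires $\eps>1$, and it gives no
information on the volume conjecture itself.
\end{remark}

\begin{remark}
The denominator $N$ of $\gamma^kx$ has the order of $\eps^k$, so a term $\mu^k$
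has the order of $N^s$ with $s=\log|\mu|/\log\eps$. By the Gelfond--Schneider
theorem, each exponent $s$ is rational or transcendental. In
Corollary~\ref{cor.golden} the exponent $s=2.297\ldots$ is transcendental,
because $\theta$ has a conjugate on the unit circle and $\varphi$ does not.
\end{remark}

\begin{remark}
Kopp \cite{Ko} suggested studying matrix-valued quantum modular cocycles at
real quadratic points. Their traces, and the relation with finite quantum
dilogarithms, are the subject of Garoufalidis--Radchenko--Wheeler \cite{GRW}.
Proposition~\ref{prop.trace} below is a trace formula of this kind, and we
claim no priority for it. The contribution of this paper is
Theorem~\ref{thm.1}, which passes from these numbers to the invariants of
arbitrary knots and 3-manifolds at roots of unity.
\end{remark}

As in \cite{GK}, the starting point is the quasi-periodicity of the quantum
dilogarithm. In Section~\ref{sec.transfer} we use it to write
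$J_K(\gamma^kx)$ in terms of $k$-th powers of transfer operators in the sense
of Ruelle \cite{Ru}. The traces of these operators are combinations of the
sums $Z_{A,B}$. Algebraic traces do not force algebraic eigenvalues in
infinite dimensions, and Theorem~\ref{thm.2} supplies the missing finiteness.
We prove it in Section~\ref{sec.finite} by Dwork's method \cite{Dw} of letting
a compact operator act on a Koszul complex. Section~\ref{sec.41} identifies the
induced map with a matrix of state-integrals when $d=1$, and proves
Theorem~\ref{thm.3}.

\section{State-sums and transfer operators}
\label{sec.transfer}

\subsection{Some lemmas on state-sums}
\label{sub.sums}

Given a datum $(A,B)$, define for $l\in\BN^d$ and $y\in\BC^d$
\begin{align*}
f(l;q)&=(-1)^{\delta\cdot l}q^{(l^TAl+\delta\cdot l)/2}
\prod_{j=1}^d(q^{-1};q^{-1})_{l_j}^{B_j},\\
g_j(y)&=(-1)^{\delta_j}\,\e((Ay)_j)\,(1-\e(-y_j))^{B_j}.
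\end{align*}
Let $e_j$ be the standard basis vectors. For $q=\e(x)$ and $l_j\ge1$ we have
$f(l;q)=g_j(lx)f(l-e_j;q)$. Equation~\eqref{eq.psi} gives $F_\tau(0)=1$ and
\begin{equation}
\label{eq.shift}
F_\tau(y+\tau e_j)=g_j(y+\tau e_j)F_\tau(y),\qquad
F_\tau(y+e_j)=g_j(y/\tau)F_\tau(y).
\end{equation}
For $\tau>0$, the function $F_\tau$ is holomorphic where all
$\operatorname{Re}y_j>-\tau$.

We call a function on $\BQ$ \emph{elementary} if it is a finite sum of terms
\begin{equation}
\label{eq.elem}
\phi(x)\,N^\nu\sum_{l\in\{0,\dots,N-1\}^d}f(l;q)\,q^{\beta\cdot l},
\qquad x=M/N,\quad q=\e(x),
\end{equation}
where $\phi$ is entire, $\nu\in\BZ$, $\beta\in\BZ^d$, and the datum has
$B\in\{0,1\}^d$. Let $[m]\in\{0,\dots,N-1\}$ denote the residue of $m$ modulo
$N$.

\begin{lemma}
\label{lem.elem}
Let $Q$ be a polynomial of degree at most $2$ on $\BZ^s$ with rational
coefficients. Let $L_0,\dots,L_p$ be affine forms with integer coefficients,
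let $c_1,\dots,c_p\in\BZ$, and let $\Theta$ be any function on $\BZ^p$. Then,
for any choice of the signs,
$$
\sum_{l\in\{0,\dots,N-1\}^s}(-1)^{L_0(l)}\e(xQ(l))\,
\Theta\big(\lfloor\tfrac{L_1(l)}N\rfloor,\dots,\lfloor\tfrac{L_p(l)}N\rfloor\big)
\prod_{i=1}^p(q^{\pm1};q^{\pm1})_{[L_i(l)]}^{c_i}
$$
is an elementary function of $x$.
\end{lemma}

\begin{proof}
Let $D$ be an even multiple of the denominators of $Q$. Write $l=Dl'+l_0$ with
$l_0\in\{0,\dots,D-1\}^s$, and treat each $l_0$ separately. We may let $l'$
run over $\{0,\dots,N-1\}^s$, provided that we record the bounds on $l$ in
$\Theta$, using further forms $L_i$ with $c_i=0$. The sign is now constant,
and $Q$ has integer coefficients apart from its constant term, which goes into
$\phi$.

The arguments of $\Theta$ are bounded independently of $N$, so we may take
$\Theta$ to be a polynomial. Since $N\lfloor m/N\rfloor=m-[m]$ and each
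summation variable equals its residue, $\Theta$ becomes a polynomial in $1/N$
and in residues of affine forms. We remove negative powers and residues by the
identities
\begin{gather*}
(q;q)_{[m]}\,(q^{-1};q^{-1})_{[-1-m]}=N,\\
[m]=\frac{3N-1}2-\frac1N\sum_{m'=0}^{N-1}q^{mm'}
(q^{-1};q^{-1})_{[m'-1]}\,(q;q)_{[-1-m']} .
\end{gather*}
The first is $\prod_{j=1}^{N-1}(1-q^j)=N$. The second follows from the first
and from the finite Fourier series
$[m]=\frac{N-1}2-\sum_{m'=1}^{N-1}q^{mm'}/(1-q^{-m'})$.

Next, give each remaining Pochhammer symbol its own variable by writing
$$
(q^{\pm1};q^{\pm1})_{[L]}=\frac1N\sum_{m,m'=0}^{N-1}q^{m'(m-L)}
(q^{\pm1};q^{\pm1})_m .
$$
Finally use $(q;q)_m=(-1)^mq^{m(m+1)/2}(q^{-1};q^{-1})_m$. Every term now has
the form \eqref{eq.elem}.
\end{proof}

The lemma applies to both invariants of Theorem~\ref{thm.1}. The number
$J_K(1/N)$ is a state-sum on a fixed $(1,1)$-tangle diagram of $K$
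\cite{K95,MM}. In the form given in \cite[\S2]{Oh}, a positive crossing with
labels $i,j,k,l$ contributes
$$
\frac{Nq^{-1/2+i-k}}
{(q;q)_{[i-j]}(q^{-1};q^{-1})_{[j-l]}(q;q)_{[l-k-1]}(q^{-1};q^{-1})_{[k-i]}}
$$
if the four residues add up to $N-1$, and $0$ otherwise. Negative crossings
have the same shape. Local extrema contribute Kronecker deltas modulo $N$ and
powers of $q^{1/2}$. All these conditions can be expressed by a function
$\Theta$. For a knot the total power of $q$ is an integer, so by Galois
conjugation the formula holds at every primitive $N$-th root of unity. Hence
$J_K$ is elementary.

Let $Y$ be obtained by surgery on a framed link $L$. Let $\langle L\rangle$ be
the sum of the unnormalized colored Jones polynomials of $L$, weighted by
quantum dimensions, over all colors from $1$ to $N-1$. We use the normalization
$$
\RT_Y=\langle L\rangle\,\langle U_+\rangle^{-\sigma_+}
\langle U_-\rangle^{-\sigma_-},
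$$
where $U_\pm$ is the unknot with framing $\pm1$, and $\sigma_\pm$ count the
positive and negative eigenvalues of the linking matrix. By the $R$-matrix
formula of \cite[\S2]{KM}, $\langle L\rangle$ is a sum over colors and labels
that satisfy linear inequalities. Each term is a sign, times a quadratic power
of $\e(x/4)$, times a ratio of symbols $(q;q)_m$ with $0\le m<N$. So
$\langle L\rangle$ is elementary. For odd $M$ we have
$\langle U_+\rangle\langle U_-\rangle=N/(2\sin^2\pi x)$. Therefore $\RT_Y$ is
a power of $2\sin^2(\pi x)/N$ times $\langle L'\rangle$, where $L'$ is the
union of $L$ with some unknots. Thus $\RT_Y$ agrees with an elementary
function.

Fix a datum. For $x=M/N$, define a $\BZ^d$-periodic function $P_x$ on
$N^{-1}\BZ^d$ by
$$
P_x(lx)=f(l;\e(x)),\qquad l\in\{0,\dots,N-1\}^d .
$$
It depends only on $x$ modulo $1$. The next lemma is a form of the reciprocity
law for Pochhammer symbols of Bettin and Drappeau \cite{BD}.

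\begin{lemma}
\label{lem.step}
Let $0<x<1$ be rational and let $x'\equiv-1/x\pmod 1$. For
$y\in N^{-1}\BZ^d\cap[0,1)^d$ we have
$$
P_x(y)=F_x(y)\,P_{x'}(y/x).
$$
\end{lemma}

\begin{proof}
Write $y=lx-m$ with $0\le l_j<N$. Then $m_j=\lfloor l_jx\rfloor$ satisfies
$0\le m_j<M=\den(x')$. The first equation of \eqref{eq.shift} gives
$F_x(lx)=f(l;\e(x))$. Since $(lx-m')/x\equiv m'x'$ for every $m'\in\BZ^d$, the
second gives $F_x(lx)=f(m;\e(x'))\,F_x(lx-m)$. All points used have
nonnegative coordinates, so no pole is met. Finally,
$f(m;\e(x'))=P_{x'}(y/x)$.
\end{proof}

\subsection{Periodic orbits}

Fix a period $\bn$.

\begin{lemma}
\label{lem.weights}
Let $\ba\in(\BN^r)^d$.
\begin{itemize}
\item[(a)] The weight $w(\ba)$ is algebraic.
\item[(b)] It does not change when a nonzero $a^j$ is replaced by a nonzero
element of $\BN^r$ with the same class in $G$.
\item[(c)] Suppose that $a^j$ has class zero. Let $w'$ be the weight obtained
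by deleting the index $j$ from $\ba$, $A$ and $B$. Then $w(\ba)=w'$ if $a^j=0$,
and $w(\ba)=\eps^{B_j}w'$ otherwise.
\end{itemize}
\end{lemma}

\begin{proof}
Put $m=-C^{-1}a\in\BQ^r$. Equation~\eqref{eq.tau} shows that
$y_i(a)=m_{i-1}\tau_i-m_i$, and that
$$
\sum_i\frac{y_i(a)y_i(a')}{\tau_i}=m^TCm',\qquad
\sum_i\frac{(\tau_i-1)y_i(a)}{\tau_i}=-\sum_ia_i .
$$
Hence the exponential factors of $F$ contribute a product of powers of the
roots of unity $\e(m^TCm')$ and $\e\big(\frac12(m^TCm-\sum_ia_i)\big)$. These
do not change when $m_i$ is increased by $1$. So they depend only on the
classes in $G$, and they equal $1$ when $a$ has class zero.

It remains to study $\Psi(a)=\prod_i\psi_{\tau_i}(y_i(a))$. Increasing $m_i$
by $1$ subtracts $1$ from $y_i$ and adds $\tau_{i+1}$ to $y_{i+1}$. By
\eqref{eq.psi}, this both multiplies and divides $\Psi$ by
\begin{equation}
\label{eq.factor}
1-\e\big(m_{i+1}-(m_i+1)\tau_{i+1}\big).
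\end{equation}

Suppose that $a$ has nonzero class. Then no two consecutive $m_i$ are
integers. So \eqref{eq.factor} is nonzero, and no $y_i$ is a zero or a pole of
$\psi_{\tau_i}$. Thus $\Psi(a)$ depends only on the class of $a$. It is
algebraic by Corollary~\ref{cor.RW}.

Clearly $\Psi(0)=1$. Suppose finally that $a\in\BN^r\setminus\{0\}$ has class
zero, so that $m\in\BZ^r$. All $y_i(a)$ are positive, which means
$m_i<\tau_im_{i-1}$. Going around the period gives $m_i<\eps^{-1}m_i$, so
$m_i\le-1$ for all $i$. The factor \eqref{eq.factor} is nonzero when
$m_i\le-2$, so we can raise every $m_i$ to $-1$. We obtain
$\Psi(a)=\prod_i\psi_{\tau_i}(1-\tau_i)=\eps$, by \eqref{eq.special}.
\end{proof}

Let $s_n(u)=1+u+\dots+u^{n-1}$, with $s_0=0$. For variables
$\xi_1,\dots,\xi_r$, with $\xi_0=\xi_r$, put
$$
\mathsf m_n(u)=\begin{pmatrix}s_{n-1}(u)&s_{n-2}(u)\\u^{n-1}&u^{n-2}\end{pmatrix},
\qquad
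\mathsf m'_i=\begin{pmatrix}s_{n_i}(\xi_i)&1\\-\xi_{i-1}&0\end{pmatrix}.
$$
We map $\BZ[\xi_1,\dots,\xi_r]$ to the group ring $\BZ[G]$ by sending $\xi^a$
to the class of $a$. Let $\Sigma\in\BZ[G]$ be the sum of all elements of $G$.

\begin{lemma}
\label{lem.count}
The polynomials
$$
\tr\big(\mathsf m_{n_r}(\xi_r)\cdots\mathsf m_{n_1}(\xi_1)\big)-1,\qquad
\tr(\mathsf m'_r\cdots\mathsf m'_1)-1-\xi_1\cdots\xi_r
$$
have no constant term. Their images in $\BZ[G]$ are $\Sigma+1$ and $\Sigma$
respectively.
\end{lemma}

\begin{proof}
At $\xi=0$ the matrix $\mathsf m_2$ is the identity, and all other matrices
equal the idempotent
$\left(\begin{smallmatrix}1&1\\0&0\end{smallmatrix}\right)$. Some $n_i$
exceeds $2$, so both traces have constant term $1$.

We check the images on characters. A character of $G$ is a tuple of roots of
unity with $\xi_i^{n_i}=\xi_{i-1}\xi_{i+1}$. For such a tuple,
\begin{align*}
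(1-\xi_i,\;1-\xi_i/\xi_{i+1})\,\mathsf m_{n_i}(\xi_i)
&=(1-\xi_{i-1},\;1-\xi_{i-1}/\xi_i),\\
(1-\xi_i,\;1-\xi_{i+1})\,\mathsf m'_i&=(1-\xi_{i-1},\;1-\xi_i).
\end{align*}
If the character is nontrivial, these row vectors are nonzero, so both
products have the eigenvalue $1$. Their determinants are
$\prod_i\xi_i^{n_i-2}=1$ and $\prod_i\xi_i$. Hence the two polynomials take the
values $1$ and $0$.

For the trivial character both products have determinant $1$. By
\eqref{eq.tau} they have the left eigenvectors $(1,1-\tau_1)$ and $(1,\tau_1)$,
with eigenvalue $\eps$. So both traces equal $\eps+\eps^{-1}=|G|+2$.
\end{proof}

\subsection{Transfer operators: proof of Theorem~\ref{thm.1}}
\label{sub.proof1}

In this section we deduce Theorem~\ref{thm.1} from Theorem~\ref{thm.2}. We
prove the expansion \eqref{eq.main} for every elementary function, and it is
enough to treat one term \eqref{eq.elem}.

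We need the following fact \cite{Ru,BJ}. Let $\Omega$ be a bounded convex
domain in a complex vector space. Let $\pi\colon\Omega\to\Omega$ be
holomorphic with relatively compact image, and let $\omega$ be a bounded
holomorphic function. Then $\pi$ has a unique fixed point $y_*$, and the
operator $h\mapsto\omega\cdot(h\circ\pi)$ is of trace class on the Bergman
space of square integrable holomorphic functions on $\Omega$. Its trace is
\begin{equation}
\label{eq.ruelle}
\omega(y_*)/\det\big(1-\pi'(y_*)\big).
\end{equation}

\smallskip\noindent\emph{Step 1: one step of the continued fraction.}
Define
$$
(u_jh)(y)=h(y+e_j),\qquad(\calR_xh)(y)=F_x(xy)\,h(xy).
$$
For $0<x<1$ put $I_0(x)=[0,1)$ and $I_1(x)=[0,1-x)$. For $\kappa\in\{0,1\}^d$
let $I_\kappa(x)=\prod_jI_{\kappa_j}(x)$. If $x=M/N$ and $h=(h_\kappa)$ is a
vector of $2^d$ functions, set
$$
\ell_x(h)=\sum_\kappa\ \sum_{y\in I_\kappa(x)\cap N^{-1}\BZ^d}P_x(y)h_\kappa(y).
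$$
The sum in \eqref{eq.elem} has this form, with $h_0(y)=\e(\beta\cdot y)$, the
other components zero, and $x$ replaced by its fractional part.

Suppose that $1/x=n-x'$ with $0<x'<1$. Then
\begin{align*}
x^{-1}I_0(x)&=[0,n-1)\sqcup\big(n-1+I_1(x')\big),\\
x^{-1}I_1(x)&=[0,n-2)\sqcup\big(n-2+I_1(x')\big).
\end{align*}
We cut $[0,n-1)$ and $[0,n-2)$ into translates of $I_0$. Since $P_{x'}$ is
periodic, Lemma~\ref{lem.step} gives
\begin{equation}
\label{eq.ell}
\ell_x(h)=\ell_{x'}(\calM_xh),\qquad
\calM_x=\big(\mathsf m_n(u_1)\otimes\dots\otimes\mathsf m_n(u_d)\big)\calR_x .
\end{equation}
Note also that $\den(x)=\den(x')/x$.

\smallskip\noindent\emph{Step 2: a single operator.}
Write $\gamma$ as in \eqref{eq.conj}. Let
$$
D_R=\{y\in\BC\ |\ -\tfrac12<\operatorname{Re}y<R,\ |\operatorname{Im}y|<R\},
$$
with $R>1$ so large that each map $y\mapsto\tau_i(y+a)$, $0\le a\le n_i$, sends
$\overline{D_R}$ into $D_R$. Let $\Delta$ be a small disc around $\tau_1$. For
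$x\in\Delta$ put $x_{r+1}=x$ and $x_i=1/(n_i-x_{i+1})$. On vectors of
holomorphic functions $h(y,x)$ on $D_R^d\times\Delta$, define
$$
(\calM h)(\cdot,x)=(x_1\cdots x_r)^{-\nu}\,
\calM_{x_r}\cdots\calM_{x_1}h(\cdot,x_1).
$$
The poles of $F_{\tau_i}(\tau_iy)$ lie where some $y_j\le-1$. So for small
$\Delta$, every entry of $\calM$ is a finite sum of operators to which
\eqref{eq.ruelle} applies. In particular $\calM$ is of trace class.

For rational $x\in\Delta$, the functional
$\hat\ell_x(h)=\den(x)^\nu\ell_x(h(\cdot,x))$ is a finite sum of point
evaluations, so it is continuous. By \eqref{eq.ell} we have
$\hat\ell_{\gamma_\bn x}=\hat\ell_x\circ\calM$. Now apply \eqref{eq.ell} to the
steps that make up $\eta$, and shrink $\Delta$ if necessary. This shows that
the value of \eqref{eq.elem} at $\eta x$ is $\hat\ell_x(h)$, for one bounded
holomorphic vector $h$ and all rational $x\in\Delta$. Its value at
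$\gamma^k\eta x$ is therefore
$$
\hat\ell_x(\calM^kh).
$$
Every rational orbit of $\gamma$ eventually enters $\eta\Delta$. The spectral
theory of compact operators now gives an expansion of the form
\eqref{eq.main}, in which $\mu$ runs over the nonzero eigenvalues of $\calM$.

\smallskip\noindent\emph{Step 3: the spectrum.}
The terms on the diagonal of $\calM$ are indexed by $d$-tuples of monomials
$\xi^{a^1},\dots,\xi^{a^d}$ of the first trace in Lemma~\ref{lem.count}. Such a
term has its fixed point at $x=\tau_1$, $y_j=y_1(a^j)$. There the derivative is
triangular, with $d$ eigenvalues $\eps^{-1}$ and one eigenvalue $\eps^{-2}$,
and the multiplier is $\eps^\nu w(\ba)$.

By Lemma~\ref{lem.count}, each $a^j$ runs over the zero vector, one nonzero
representative of every class in $G$, and one more nonzero vector of class
zero. Lemma~\ref{lem.weights} then gives
$$
\tr\calM=\frac{\eps^\nu}{(1-\eps^{-2})(1-\eps^{-1})^d}
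\sum_{S\subset\{1,\dots,d\}}Z_{A_S,B_S}(\bn)\prod_{j\notin S}(1+\eps^{B_j}),
$$
where $(A_S,B_S)$ is the restriction of the datum to $S$. The operator
$\calM^k$ is the one attached to $\bn^k$. So Theorem~\ref{thm.2}, applied to
each $(A_S,B_S)$, gives
\begin{equation}
\label{eq.trM}
\tr\calM^k=\frac{\eps^{\nu k}}{1-\eps^{-2k}}\sum_S\
\prod_{j\notin S}\frac{1+\eps^{kB_j}}{1-\eps^{-k}}\
\sum_\lambda\chi_S(\lambda)\lambda^k .
\end{equation}

Let $\Lambda$ be the finite set of numbers $\eps^{\nu+d}\lambda$ with $\lambda$
as in \eqref{eq.trM}. Expanding the geometric series turns the right side into
an absolutely convergent sum $\sum_\mu c_\mu\mu^k$ over
$\mu\in\Lambda\eps^{-\BN}$. By Lidskii's theorem, the left side is the sum of
the $k$-th powers of the eigenvalues of $\calM$. Multiply by $t^k$, sum over
$k\ge1$, and compare the poles of the two meromorphic functions of $t$. It
follows that every nonzero eigenvalue of $\calM$ lies in $\Lambda\eps^{-\BN}$.
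This proves Theorem~\ref{thm.1}. \qed

\section{Proof of Theorem~\ref{thm.2}}
\label{sec.finite}

For $\tau>0$ define operators
$$
(v_jh)(y)=g_j(y+\tau e_j)\,h(y+\tau e_j),\qquad j=1,\dots,d.
$$
By \eqref{eq.shift}, $v_j$ is translation by $\tau e_j$ conjugated by
$F_\tau$, so the $v_j$ commute with each other. They commute with the $u_j$
because the $g_j$ are periodic. We identify periodic entire functions with
holomorphic functions on $(\BC^*)^d$, by putting $z_j=\e(y_j)$.

\subsection{A finiteness statement}

The following proposition holds for every symmetric $A$. This generality is
needed, since we have no control over the matrices that
Lemma~\ref{lem.elem} produces.

\begin{proposition}
\label{prop.finite}
Let $\tau$ be a real quadratic irrational and let $B\in\{0,1\}^d$. The Koszul
complex of $1-v_1,\dots,1-v_d$ on $\calO((\BC^*)^d)$ has finite-dimensional
cohomology.
\end{proposition}

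\begin{proof}
Put $q=\e(\tau)$. Liouville's inequality gives a constant $c_0>0$ with
\begin{equation}
\label{eq.liouville}
|q^n\pm1|\ge c_0/|n|,\qquad n\in\BZ\setminus\{0\}.
\end{equation}
Let $\Log\colon(\BC^*)^d\to\BR^d$ be the map $z\mapsto(\log|z_j|)$, and let
$\calF=\Log_*\calO$. A section of $\calF$ over a connected open set $U$ is a
Laurent series $\sum h_mz^m$ with $\sum|h_m|e^{m\cdot p}<\infty$ for all
$p\in U$.

A \emph{monomial} is an operator $X=\pm q^cz^a\sigma^b$, where $c\in\BZ$,
$a,b\in\BZ^d$ and $\sigma^bz^m=q^{b\cdot m}z^m$. Since $|q|=1$, it acts on the
sheaf $\calF$. It multiplies the supremum norm on the torus $\Log^{-1}(p)$ by
$|X|_p=e^{a\cdot p}$.

Let $U_j=(-1)^{\delta_j}\sigma^{e_j}z^{Ae_j}$, $X_j=U_j^{-1}$ and
$Y_j=z_j^{-1}$. Then
\begin{equation}
\label{eq.system}
X_jY_j=q^{\pm1}Y_jX_j,\quad\text{and monomials with different indices commute.}
\end{equation}
We have $1-v_j=-U_jD_j$, where $D_j=1-X_j-B_jY_j$ is a binomial or a trinomial.
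A Koszul complex does not change, up to isomorphism, when one of its operators
is multiplied on either side by an invertible operator that commutes with the
others. So we may study the complex of sheaves $\calF^\bullet$ given by
$D_1,\dots,D_d$ on $\calF$.

We claim that the cohomology sheaves of $\calF^\bullet$ are locally constant on
every open ray from the origin. Fix $p\ne0$. We simplify the complex near $p$.

Suppose that $D_j=1-X-Y$ is a trinomial and that $1,|X|_p,|Y|_p$ are not all
equal. Divide $D_j$ on the left by a largest term and rename the other two.
This preserves \eqref{eq.system}, and we may arrange that $|Y|_p<1$. Write
$XY=q'YX$ with $q'=q^{\pm1}$, and put
$$
E(t)=\exp\sum_{n\ge1}\frac{t^n}{n(1-q'^{\,n})}.
$$
By \eqref{eq.liouville}, $E$ is holomorphic and nonzero for $|t|<1$. Hence
$E(Y)$ and $E(q'Y)$ are automorphisms of $\calF$ near $p$. From
$E(q't)=(1-t)E(t)$ we get
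$$
(1-X-Y)\,E(Y)=E(q'Y)\,(1-X).
$$
So near $p$ we may replace $D_j$ by the binomial $1-X$. We do this for every
such $j$.

If some binomial $1-X_j$ has $|X_j|_p\ne1$, then a geometric series inverts it
near $p$, and the complex is exact near $p$. Otherwise $p$ lies in the rational
subspace $L\subset\BR^d$ on which all monomials that occur in $D_1,\dots,D_d$
have size $1$.

Let $b\in L\cap\BZ^d$. Then $\sigma^b$ commutes with every $X_j$, and with
$Y_j$ whenever $D_j$ is a trinomial. By \eqref{eq.system}, the exponent vectors
of the $X_j$ and $Y_j$ form a symplectic basis of $\BZ^{2d}$, up to signs.
Expand $\sigma^b$ in this basis. As $q$ is not a root of unity, the commutation
relations force
$$
\sigma^b=c_b\prod_{D_j\text{ binomial}}X_j^{k_j},\qquad c_b\in\pm q^\BZ .
$$
Thus $\sigma^b-c_b$ is a combination of the binomials $D_j$, with coefficients
that are Laurent polynomials in the corresponding $X_j$. These coefficients
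commute with all of $D_1,\dots,D_d$. Hence $\sigma^b-c_b$ is homotopic to zero
on the Koszul complex.

Choose a basis $b_1,\dots,b_s$ of $L\cap\BZ^d$, and split Laurent series by
their exponents:
$$
\calF=\calF_0\oplus\calF_1\oplus\dots\oplus\calF_s .
$$
Here $\calF_0$ contains the exponents $m$ with $q^{b_i\cdot m}=c_{b_i}$ for all
$i$, and $\calF_i$ contains those for which this first fails at $i$. The
operators $D_j$ and the homotopies preserve each summand. For $i\ge1$, the
operator $\sigma^{b_i}-c_{b_i}$ is invertible on $\calF_i$, because by
\eqref{eq.liouville} its inverse multiplies $h_m$ by $O(1+|m|)$. So the Koszul
complex of $\calF_i$ is exact.

Any two exponents in $\calF_0$ differ by a vector orthogonal to $L$. Therefore
a section of $\calF_0$ over a convex open set $U$ converges on $U+L$. So the
Koszul complex of $\calF_0$ is pulled back from $\BR^d/L$, and its cohomology
sheaves are constant on $L$. The ray through $p$ lies in $L$, which proves the
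claim.

A bounded complex of sheaves on $\BR^d$ whose cohomology sheaves are locally
constant on open rays has the same hypercohomology on $\BR^d$ and on the open
unit ball $U$ \cite[\S3.7]{KS}. The preimage under $\Log$ of a convex open set
is a Stein manifold, so on such sets the hypercohomology of $\calF^\bullet$ is
the cohomology of its complex of sections. Hence the restriction
$\calO((\BC^*)^d)\to\calO(\Log^{-1}U)$ induces an isomorphism on Koszul
cohomology. This restriction is a compact map of Fr\'echet spaces. By
Schwartz's theorem, as in Cartan--Serre \cite{CS}, a compact map of Fr\'echet
complexes can induce an isomorphism on cohomology only if the cohomology is
finite-dimensional.
\end{proof}

\subsection{The trace formula}

Fix a period $\bn$ and any datum $(A,B)$. Let $\Pi$ be the half-plane
$\operatorname{Re}y>-\frac12$. Let $\calK_i$ be the Koszul complex of the $2d$
commuting operators $1-u_j$ and $1-v_j$ on $\calO(\Pi^d)$, with $\tau=\tau_i$.
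For $d=1$ it is
$$
\calO\longrightarrow\calO^2\longrightarrow\calO,\qquad
c\mapsto\big((1-v)c,(u-1)c\big),\quad(h,h')\mapsto(1-u)h+(1-v)h',
$$
in degrees $0,1,2$.

\begin{lemma}
\label{lem.periodic}
The inclusion of periodic entire functions identifies the Koszul cohomology of
$1-v_1,\dots,1-v_d$ on $\calO((\BC^*)^d)$ with $H^\bullet(\calK_i)$.
\end{lemma}

\begin{proof}
We treat one variable at a time. It suffices to show that for a Stein manifold
$\Omega$, the operator $1-u$ on $\calO(\Pi\times\Omega)$ is onto, with kernel
$\calO(\BC/\BZ\times\Omega)$. The statement about the kernel is clear. Given
$h$, write $h=h_-+h_+$ with $h_\pm$ smooth, $h_-=0$ for
$\operatorname{Re}y\ge1$ and $h_+=0$ for $\operatorname{Re}y\le0$. The locally
finite sum
$$
c(y)=\sum_{m\ge0}h_-(y+m)-\sum_{m\ge1}h_+(y-m)
$$
satisfies $(1-u)c=h$. The form $\bar\partial c$ is periodic, so it is
$\bar\partial$-exact on the Stein manifold $\BC/\BZ\times\Omega$. Subtracting a
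periodic function therefore makes $c$ holomorphic.
\end{proof}

Write $\calR=\calR_{\tau_i}$ and $n=n_i$, and let $v_j$ and $v'_j$ be the
operators for $\tau_i$ and $\tau_{i+1}$. The operator $\calR$ preserves
$\calO(\Pi^d)$. Equation~\eqref{eq.shift} and the relation
$\tau_i\tau_{i+1}+1=n\tau_i$ give
\begin{equation}
\label{eq.intertwine}
\calR v_j=u_j\calR,\qquad v'_j\calR u_j=u_j^n\calR .
\end{equation}
For $d=1$, define $T_i\colon\calK_i\to\calK_{i+1}$ in degrees $0,1,2$ by
\begin{equation}
\label{eq.T}
\calR u,\qquad
\begin{pmatrix}s_n(u)\calR&\calR\\-\calR u&0\end{pmatrix},\qquad\calR .
\end{equation}
This is a chain map, because \eqref{eq.intertwine} implies
$\calR(1-v)=(1-u)\calR$ and
$$
(1-u)s_n(u)\calR=\calR(1-u)+(1-v')\calR u .
$$
For general $d$ we take the tensor product of $d$ copies of \eqref{eq.T}. Here
the tensor product of entries $u_j^{a_j}\calR u_j^{b_j}$ means
$u^a\calR u^b$. The relations \eqref{eq.intertwine} hold for each $j$
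separately, so this is again a chain map. Put $T=T_r\cdots T_1$.

\begin{proposition}
\label{prop.trace}
If $H^\bullet(\calK_1)$ is finite-dimensional, then for all $k\ge1$
$$
\sum_p(-1)^{d-p}\tr\big(T^k\,|\,H^p(\calK_1)\big)
=\frac{Z_{A,B}(\bn^k)}{(1-\eps^{-k})^d}.
$$
\end{proposition}

\begin{proof}
Replacing $\bn$ by $\bn^k$, we may assume that $k=1$. Take $R$ large. Let
$\mathcal B^\bullet$ be the complex obtained from $\calK_1$ by using, in degree
$p$, the Bergman space of $D_{R-p}^d$ in place of $\calO(\Pi^d)$. Its
differentials are bounded, and $T$ acts on it as a chain map of trace class.

We compute the traces by \eqref{eq.ruelle}. Record a factor $u$ between
$\calR_{\tau_{i+1}}$ and $\calR_{\tau_i}$ by the variable $\xi_i$. A factor $u$
at the right end is recorded by $\xi_r$, since moving it to the left end
changes neither the multiplier at the fixed point nor the derivative. The
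three maps \eqref{eq.T} then become $\xi_{i-1}$, $\mathsf m'_i$ and $1$. A
$d$-tuple of monomials $\xi^{a^j}$ contributes $w(\ba)/(1-\eps^{-1})^d$. The
second half of Lemma~\ref{lem.count} and Lemma~\ref{lem.weights}(b) give
\begin{equation}
\label{eq.str}
\sum_p(-1)^{d-p}\tr(T\,|\,\mathcal B^p)=\frac{Z_{A,B}(\bn)}{(1-\eps^{-1})^d}.
\end{equation}

For $\lambda\ne0$, let $E_\lambda^\bullet\subset\mathcal B^\bullet$ be the
generalized eigenspace of $T$. It is a finite-dimensional subcomplex, and the
spectral projection onto it is a chain map.

For all large $R'$, the operator $T$ takes functions holomorphic on $D_{R'}^d$
to functions holomorphic on $D_{R'+1}^d$. Suppose that $h\in\mathcal B^\bullet$
and $(T-\lambda)h\in\calK_1$. Repeated use of
$\lambda h=Th-(T-\lambda)h$ shows that $h\in\calK_1$. It follows that
$E_\lambda^\bullet\subset\calK_1$, and that $T-\lambda$ is bijective on the
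kernel of the spectral projection in $\calK_1$. Hence $H^p(E_\lambda^\bullet)$
is the generalized $\lambda$-eigenspace of $T$ on $H^p(\calK_1)$.

By Lidskii's theorem, the left side of \eqref{eq.str} equals
$$
\sum_{\lambda\ne0}\lambda\sum_p(-1)^{d-p}\dim E_\lambda^p
=\sum_{\lambda\ne0}\lambda\sum_p(-1)^{d-p}\dim H^p(E_\lambda^\bullet),
$$
and the proposition follows.
\end{proof}

We can now finish the proof of Theorem~\ref{thm.2}. By
Proposition~\ref{prop.finite} and Lemma~\ref{lem.periodic}, the space
$H^\bullet(\calK_1)$ is finite-dimensional. Proposition~\ref{prop.trace} gives
the stated formula, where $\chi(\lambda)$ is the alternating sum of the
multiplicities of the eigenvalue $\lambda$, and we discard those $\lambda$ with
$\chi(\lambda)=0$. By Lemma~\ref{lem.weights}(a), the rational function
$$
\sum_\lambda\chi(\lambda)\frac{\lambda t}{1-\lambda t}
=\sum_{k\ge1}\frac{Z_{A,B}(\bn^k)}{(1-\eps^{-k})^d}\,t^k
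$$
has algebraic Taylor coefficients. It therefore belongs to
$\overline\BQ(t)$, and its poles $1/\lambda$ are algebraic. \qed

\section{One-dimensional state-integrals and the $4_1$ knot}
\label{sec.41}

\subsection{The matrix of state-integrals}

Let $d=1$ and $B>A>0$, as in \eqref{eq.IAB}. Then $g(y)=\mathsf g(\e(y))$ with
$\mathsf g(z)=(-z)^A(1-z^{-1})^B$. Let $\mathcal V$ be the span of the $B$
monomials $z^m$ with $A-B<m\le A$.

\begin{lemma}
\label{lem.V}
For real $\tau$, the operator $1-v$ is injective on $\calO(\BC^*)$, and
$\mathcal V$ is a complement to its image.
\end{lemma}

\begin{proof}
Suppose that $(1-v)c=h\in\mathcal V$. On each circle around $0$ we have
$(\min|\mathsf g|-1)\max|c|\le\max|h|$. So $c$ is bounded as $z\to\infty$ and
tends to $0$ as $z\to0$. Hence $c=0$.

The exponents of $(1-v)z^m$ range from $m+A-B$ to $m+A$. The coefficients are
bounded independently of $m$, and the two extreme ones have modulus $1$. By
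induction on $|m|$, we can write $z^m=h_m+(1-v)c_m$. Here $h_m\in\mathcal V$,
the exponents of $c_m$ have absolute value at most $|m|$, and all coefficients
grow at most exponentially in $|m|$. The Laurent coefficients of an element of
$\calO(\BC^*)$ decay faster than any exponential, so we may sum these
identities.
\end{proof}

Let $\calC$ be the contour that runs from $\infty e^{-3\pi\im/4}$ through $0$
to $\infty e^{3\pi\im/4}$. By \eqref{eq.asymp} and $B>A>0$, the function
$F_\tau$ has Gaussian decay along $\calC$ and its translates. For $\tau>0$,
$\tilde q=\e(-1/\tau)$ and $h\in\mathcal V$, define
\begin{equation}
\label{eq.W}
(W_\tau h)(z)=\frac1\tau\int_\calC F_\tau(y)\,h(\e(y))\,
\frac{\mathsf g(\e(y/\tau))-\mathsf g(\tilde qz)}
{\e(y/\tau)/(\tilde qz)-1}\,dy .
\end{equation}
The quotient is a Laurent polynomial in $z$ and $\e(y/\tau)$, and as a function
of $z$ it lies in $\mathcal V$. So $W_\tau$ is an endomorphism of $\mathcal V$.
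Its entries are combinations of the integrals \eqref{eq.IAB} with exponentials
inserted, and they are analytic in $\tau$. For rational $x$ put
$$
S_x(h)=\sum_{l=0}^{N-1}f(l;q)\,h(q^l).
$$

\begin{lemma}
\label{lem.W}
(a) The map $H^1(\calK_i)\to H^1(\calK_{i+1})$ induced by $T_i$ is
$W_{\tau_i}$, when both spaces are identified with $\mathcal V$.

(b) Let $x,x'\in(0,1)$ be rational with $1/x=n-x'$, and let $h\in\mathcal V$.
Then
$$
S_x(h)=S_{x'}(W_xh)+O(1),
$$
uniformly for $x$ in compact subsets of $(0,1)$.
\end{lemma}

\begin{proof}
Let $\tau,\tau'\in(0,1)$ with $1/\tau=n-\tau'$. We regard $h$ as a periodic
function of $y$ and put $\phi=\calR_\tau h$. For $y\in\Pi$ let
$$
c(y)=\int\frac{\phi(t)}{\e(t-y)-1}\,dt .
$$
The contour has the same ends as $\calC$. It leaves the poles of $\phi$ and the
points $y-1,y-2,\dots$ on its left, and the points $y,y+1,\dots$ on its right.
Then $c\in\calO(\Pi)$, and the residue at $t=y$ gives $(u-1)c=\phi$.

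In the integral for $c(y+n)$, replace $t$ by $t+1/\tau=t+n-\tau'$. By
\eqref{eq.shift} we have $\phi(t+1/\tau)=g(t)\phi(t)$. Therefore
\begin{equation}
\label{eq.c}
\big((u^n-v')c\big)(y)=\int\phi(t)\,\frac{g(t)-g(y+\tau')}{\e(t-y-\tau')-1}\,dt
=(W_\tau h)(\e(y)).
\end{equation}

For (a), the class of $h$ is represented by the cocycle $(h,0)$, and
$T_i(h,0)=(s_n(u)\phi,-\phi)$. Adding the coboundary of $c$ gives
$((u^n-v')c,0)$.

For (b), take $\tau=x$. For an interval $I$, let $\Sigma_I$ be the sum of
$P_{x'}(y)c(y)$ over $y\in I\cap M^{-1}\BZ$. Lemma~\ref{lem.step} and
$\phi=(u-1)c$ give
$$
S_x(h)=\Sigma_{[1,\,n+1-x')}-\Sigma_{[0,\,n-x')}
=\Sigma_{[n-x',\,n+1-x')}-\Sigma_{[0,1)} .
$$
The product $P_{x'}(y)g(y+x')$ equals $P_{x'}(y+x')$, except that it vanishes
when $y+x'\in\BZ$. Multiply \eqref{eq.c} by $P_{x'}(y)$ and sum over
$y\in[-x',1-x')$. This gives
$$
S_{x'}(W_xh)=\Sigma_{[n-x',\,n+1-x')}-\Sigma_{(0,1)} .
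$$
Hence $S_x(h)=S_{x'}(W_xh)-c(0)$, and $c(0)$ is continuous in $x$.
\end{proof}

\subsection{The case of the $4_1$ knot: proof of Theorem~\ref{thm.3}}

Let $(A,B)=(1,2)$. Then $f(l;q)=|(q;q)_l|^2$ and $J_{4_1}(x)=S_x(1)$
\cite{K97}. We have $\mathsf g(z)=2-z-z^{-1}$, and $\mathcal V$ has the basis
$1,z$. The quotient in \eqref{eq.W} is $\e(-y/\tau)-\tilde qz$.

\begin{lemma}
\label{lem.det}
For irrational $\tau>0$ and $q=\e(\tau)$ we have
$\det W_\tau=\tilde q/(q\tau^3)$.
\end{lemma}

\begin{proof}
Consider the entire functions
$$
I(s)=\int_\calC F_\tau(y)\,\e(sy/\tau)\,dy,\qquad
D(s)=I(s)I(s+1+\tau)-I(s+1)I(s+\tau).
$$
We have $\tau W_\tau1=I(-1)-\tilde qI(0)z$ and
$\tau W_\tau z=I(\tau-1)-\tilde qI(\tau)z$. Thus
$\det W_\tau=-\tilde q\tau^{-2}D(-1)$.

Translating the contour by $\tau$ and by $1$, and using \eqref{eq.shift}, we
find
\begin{align*}
qI(s+\tau)+q^{-1}I(s-\tau)&=(2-\e(-s))\,I(s),\\
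I(s+1)+I(s-1)&=(2-\e(-s/\tau))\,I(s).
\end{align*}
It follows that $D(s)=q^{-2}D(s-\tau)=D(s-1)$. So $\e(2s)D(s)$ has the periods
$1$ and $\tau$, and it is constant.

To find the constant, let $\operatorname{Im}s\to-\infty$ with
$\operatorname{Re}s$ bounded. Move the contour to the left of the first pole
$y=-\tau$, near which $F_\tau(y)\sim(2\pi)^{-2}(y+\tau)^{-2}$. We obtain
$\e(s)I(s)=-s/\tau+\text{const}$, up to an exponentially small error. This
gives $\e(2s)D(s)=-1/(q\tau)$.
\end{proof}

Let $W=W_{\tau_r}\cdots W_{\tau_1}$. Lemmas~\ref{lem.periodic}, \ref{lem.V} and
\ref{lem.W}(a), together with Proposition~\ref{prop.trace}, compute its trace.
Lemma~\ref{lem.det} computes its determinant, since
$\e(-1/\tau_i)=\e(\tau_{i+1})$. We get
$$
\tr W=\frac{Z_{1,2}(\bn)}{1-\eps^{-1}},\qquad\det W=\eps^3 .
$$
By \eqref{eq.conjpsi}, $F_\tau(y)=|\psi_\tau(y)|^2$ for real $y$. So all
weights are nonnegative, and the zero class has weight $\eps^2$. Hence
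$\tr W>\eps^2+\eps$. The eigenvalues of $W$ are therefore real, and they
satisfy $\lambda>\eps^2>\eps>\lambda'>0$.

Let $x_k=\gamma_\bn^kx$ with $k$ large, and let
$\mathbf s_k=(S_{x_k}(1),S_{x_k}(z))$. By Lemma~\ref{lem.W}(b),
\begin{equation}
\label{eq.rec}
\mathbf s_{k+1}=\mathbf s_k\big(W+O(\eps^{-2k})\big)+O(1).
\end{equation}
Both entries of $\mathbf s_k$ are values of elementary functions, by
Lemma~\ref{lem.elem}. So they have expansions of the form \eqref{eq.main}. The
term $l=N-1$ shows that $S_{x_k}(1)\ge\den(x_k)^2$. Hence the largest modulus
$\rho$ that occurs in these expansions is at least $\eps^2$.

Let $\mathbf t_k$ be the sum of the terms of modulus $\rho$. By \eqref{eq.rec},
$\mathbf t_{k+1}-\mathbf t_kW=O(\rho_1^k)$ for some $\rho_1<\rho$, and this
forces $\mathbf t_{k+1}=\mathbf t_kW$. Since $\lambda'<\eps^2$, we conclude
that $\rho=\lambda$ and that $\lambda^{-k}\mathbf s_k$ tends to a nonzero
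vector.

For a general $\gamma$, apply Lemma~\ref{lem.W}(b) to the steps that make up
$\eta$ in \eqref{eq.conj}. This multiplies the limit by a matrix that is
invertible by Lemma~\ref{lem.det}. Finally $|S_x(z)|\le S_x(1)$, so the first
entry of the limit is positive. \qed

\appendix

\section{Properties of the quantum dilogarithm}
\label{sec.QDL}

We use the following facts, for which see \cite[App.~A]{AK} and
\cite[App.~A]{GK}. The function $\Phi_\bb(t)=\Phi_{1/\bb}(t)$ is meromorphic in
$(t,\bb)$ for $\operatorname{Re}\bb>0$. Its poles are the points
$\frac\im2(\bb+\bb^{-1})+\im\BN\bb+\im\BN\bb^{-1}$, and its zeros are their
negatives. It satisfies
\begin{gather*}
\Phi_\bb(t-\tfrac\im2\bb^{\pm1})=(1+e^{2\pi\bb^{\pm1}t})\,
\Phi_\bb(t+\tfrac\im2\bb^{\pm1}),\\
\Phi_\bb(t)\Phi_\bb(-t)=e^{\pi\im t^2+\pi\im(\bb^2+\bb^{-2})/12}.
\end{gather*}
For $\bb>0$ we have $\overline{\Phi_\bb(t)}=1/\Phi_\bb(\bar t)$. As
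$t\to\infty$ in a closed sector that avoids the imaginary axis,
\begin{equation}
\label{eq.asymp}
\Phi_\bb(t)\sim1\quad(\operatorname{Re}t<0),\qquad
\Phi_\bb(t)\sim\Phi_\bb(0)^2e^{\pi\im t^2}\quad(\operatorname{Re}t>0).
\end{equation}

It follows that $\psi_\tau$ has its poles at $-\tau-\BN\tau-\BN$ and its zeros
at $1+\BN\tau+\BN$, and that
\begin{equation}
\label{eq.psi}
\psi_\tau(y+\tau)=(1-\e(-y-\tau))\,\psi_\tau(y),\qquad
\psi_\tau(y+1)=(1-\e(-y/\tau))\,\psi_\tau(y).
\end{equation}
For real $y$ and $\tau>0$,
\begin{equation}
\label{eq.conjpsi}
\overline{\psi_\tau(y)}=\e\!\left(\frac{y(y+\tau-1)}{2\tau}\right)\psi_\tau(y).
\end{equation}
Equation~\eqref{eq.psi} gives
$\psi_\tau(y+1-\tau)/\psi_\tau(y)=(1-\e(-y/\tau))/(1-\e(-y))$. Let $y\to0$, and
note that $\psi_\tau(1-\tau)=\Phi_\bb(-t_0)/\Phi_\bb(t_0)$. We obtain
\begin{equation}
\label{eq.special}
\psi_\tau(1-\tau)=\tau^{-1},\qquad
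\Phi_\bb(t_0)^2=\tau\,e^{\pi\im(3-\tau-\tau^{-1})/6}.
\end{equation}

In the notation of \cite{RW}, we have
$\Phi_{S,0,0}(\zeta;1/\tau)=\Phi_\bb(\im\bb\zeta-t_0)$. The next statement is
Theorem~1 of that paper, written with the product formula of its
Proposition~2(ii).

\begin{theorem}[Radchenko--Wheeler]
\label{thm.RW}
Let $\bn$ be a period. Let $\zeta_1,\dots,\zeta_r$ be real numbers such that,
for all $i$ modulo $r$, we have $\tau_{i+1}\zeta_{i+1}-\zeta_i\in\BZ$ and
$\zeta_i\notin\BZ+\BZ\tau_i^{-1}$. Then
$\prod_i\Phi_{S,0,0}(\zeta_i;1/\tau_i)$ is algebraic.
\end{theorem}

\begin{corollary}
\label{cor.RW}
If $a\in\BZ^r$ has nonzero class in $G$, then $\prod_i\psi_{\tau_i}(y_i(a))$ is
algebraic.
\end{corollary}

\begin{proof}
The numbers $\zeta_i=(1-y_i(a))/\tau_i-1$ satisfy the hypotheses of
Theorem~\ref{thm.RW}, by \eqref{eq.tau} and \eqref{eq.cycle}. The value
$\Phi_{S,0,0}(\zeta_i;1/\tau_i)$ is the numerator of $\psi_{\tau_i}(y_i(a))$ in
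\eqref{eq.F}. The product of the denominators is algebraic by
\eqref{eq.special}, because $\sum_i(\tau_i+\tau_i^{-1})=\sum_in_i$.
\end{proof}

\begin{thebibliography}{GRW}

\bibitem[AB]{AB}
C.~Aistleitner and B.~Borda, \emph{Quantum invariants of hyperbolic knots and
extreme values of trigonometric products}, Math. Z. \textbf{302} (2022),
759--782.

\bibitem[AK]{AK}
J.~E.~Andersen and R.~Kashaev, \emph{A TQFT from quantum Teichm\"uller theory},
Comm. Math. Phys. \textbf{330} (2014), 887--934.

\bibitem[BJ]{BJ}
O.~Bandtlow and O.~Jenkinson, \emph{On the Ruelle eigenvalue sequence}, Ergodic
Theory Dynam. Systems \textbf{28} (2008), 1701--1711.

\bibitem[BD]{BD}
S.~Bettin and S.~Drappeau, \emph{Modularity and value distribution of quantum
invariants of hyperbolic knots}, Math. Ann. \textbf{382} (2022), 1631--1679.

\bibitem[CS]{CS}
H.~Cartan and J.-P.~Serre, \emph{Un th\'eor\`eme de finitude concernant les
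vari\'et\'es analytiques compactes}, C. R. Acad. Sci. Paris \textbf{237}
(1953), 128--130.

\bibitem[Dw]{Dw}
B.~Dwork, \emph{On the zeta function of a hypersurface}, Publ. Math. IH\'ES
\textbf{12} (1962), 5--68.

\bibitem[Fa]{Fa}
L.~D.~Faddeev, \emph{Discrete Heisenberg--Weyl group and modular group}, Lett.
Math. Phys. \textbf{34} (1995), 249--254.

\bibitem[GK]{GK}
S.~Garoufalidis and R.~Kashaev, \emph{Evaluation of state integrals at rational
points}, Commun. Number Theory Phys. \textbf{9} (2015), 549--582,
arXiv:1411.6062.

\bibitem[GRW]{GRW}
S.~Garoufalidis, D.~Radchenko and C.~Wheeler, \emph{Real quadratic fields and
finite quantum dilogarithms II: traces of quantum modular cocycles},
arXiv:2611.12257.

\bibitem[GZ]{GZ}
S.~Garoufalidis and D.~Zagier, \emph{Knots, perturbative series and quantum
modularity}, SIGMA \textbf{20} (2024), Paper 055.

\bibitem[K95]{K95}
R.~Kashaev, \emph{A link invariant from quantum dilogarithm}, Modern Phys.
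Lett. A \textbf{10} (1995), 1409--1418.

\bibitem[K97]{K97}
R.~Kashaev, \emph{The hyperbolic volume of knots from the quantum dilogarithm},
Lett. Math. Phys. \textbf{39} (1997), 269--275.

\bibitem[KS]{KS}
M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Grundlehren Math.
Wiss. 292, Springer, 1990.

\bibitem[KM]{KM}
R.~Kirby and P.~Melvin, \emph{The 3-manifold invariants of Witten and
Reshetikhin--Turaev for $\mathrm{sl}(2,\BC)$}, Invent. Math. \textbf{105}
(1991), 473--545.

\bibitem[Ko]{Ko}
G.~S.~Kopp, \emph{The Shintani--Faddeev modular cocycle: Stark units from
$q$-Pochhammer ratios}, arXiv:2411.06763.

\bibitem[MM]{MM}
H.~Murakami and J.~Murakami, \emph{The colored Jones polynomials and the
simplicial volume of a knot}, Acta Math. \textbf{186} (2001), 85--104.

\bibitem[Oh]{Oh}
T.~Ohtsuki, \emph{On the asymptotic expansion of the Kashaev invariant of the
$5_2$ knot}, Quantum Topol. \textbf{7} (2016), 669--735.

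\bibitem[RW]{RW}
D.~Radchenko and C.~Wheeler, \emph{Real quadratic fields and finite quantum
dilogarithms I}, arXiv:2609.21892.

\bibitem[Ru]{Ru}
D.~Ruelle, \emph{Zeta-functions for expanding maps and Anosov flows}, Invent.
Math. \textbf{34} (1976), 231--242.

\bibitem[Sh]{Sh}
T.~Shintani, \emph{On a Kronecker limit formula for real quadratic fields},
J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{24} (1977), 167--199.

\bibitem[Z81]{Za81}
D.~Zagier, \emph{Zetafunktionen und quadratische K\"orper}, Springer, 1981.

\bibitem[Z10]{Za}
D.~Zagier, \emph{Quantum modular forms}, Quanta of maths, Clay Math. Proc. 11,
Amer. Math. Soc., 2010, 659--675.

\end{thebibliography}
\end{document}
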